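# Weak solutions in place of dissipative solutions: energy equality, stability and a semiflow for the Euler equations with arbitrary $L^2$ data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lasarzik proposed to make incompressible flow well posed by selecting a dissipative solution, which need not solve the equations. We show that for the Euler equations one can stay within genuine weak solutions, in every dimension and on every bounded Lipschitz domain or torus. All finite-energy data and forces admit a global weak solution satisfying the energy equality at all times but at most one. They also admit one satisfying the energy inequality between any two times. Uniqueness is equivalent to strong continuous dependence. Without force, there is a measurable semiflow on all of $L^2_\sigma$ made of weak solutions with nonincreasing energy. We also show that Lasarzik's continuity assertion is false as stated, and that it holds in the strong topology for generic data, for both Euler and Navier–Stokes.

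## 1. Introduction

### 1.1 Setting

Let $d\ge2$, and let $\Omega$ be a bounded Lipschitz domain in $\mathbb R^d$ or the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Let $H$ be the $L^2$-closure of the smooth compactly supported divergence-free fields, with product $(\cdot,\cdot)$ and norm $\|\cdot\|$. Write $D\varphi$ for the symmetric gradient and $\langle A,B\rangle=\int_\Omega A:B$. Put
$$V=H\cap H^1,\qquad \mathcal V=\{\varphi\in V:D\varphi\in L^\infty\},\qquad K=\{\varphi\in\mathcal V:D\varphi\le I\text{ a.e.}\}.$$
If $\varphi\in\mathcal V$, then $\pm\varepsilon\varphi\in K$ for small $\varepsilon$.

The data are $z=(v_0,f)\in X:=H\times L^1(0,\infty;H)$. Let $C_w$ be the space of weakly continuous paths $[0,\infty)\to H$, with locally uniform weak convergence. For $v\in C_w$ with $v(0)=v_0$, define the energy budget, the energy loss and the residual:
$$e_v(t)=\|v_0\|^2+2\int_0^t(f,v),\qquad \delta_v(t)=e_v(t)-\|v(t)\|^2,$$
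$$\mathcal E_v(s,t;\varphi)=(v(t)-v(s),\varphi)-\int_s^t\big[\langle v\otimes v,D\varphi\rangle+(f,\varphi)\big].$$

We call $v$ a **weak solution** of the Euler equations if $\mathcal E_v(s,t;\varphi)=0$ for all $s<t$ and $\varphi\in\mathcal V$. On the torus this is the usual notion. On a domain it is more demanding than the distributional notion, since test fields need not vanish at the boundary.

A weak solution is **admissible** if $\delta_v\ge0$. It is **strongly admissible** if $\delta_v$ is nondecreasing, that is, if the energy inequality holds between every pair of times.

We call $v$ a **relaxed solution**, and write $v\in\mathcal R(z)$, if
$$\mathcal E_v(s,t;\varphi)\le\int_s^t\delta_v\qquad\text{for all } s<t,\ \varphi\in K.\tag{1}$$
This is the energy-variational formulation of [2, 3], with auxiliary energy $e_v/2$ and test space $\mathcal V$. Admissible weak solutions are relaxed solutions. On the torus, so are barycentres of admissible measure-valued solutions.

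### 1.2 Previous results

Lasarzik [1, Theorems 2.3, 3.3, 4.2] minimizes $\int_0^T\|v\|^2$ over dissipative solutions in the style of P.-L. Lions. He obtains a unique minimizer for Euler and Navier–Stokes, and asserts that it depends weakly-$*$ continuously on the data.

Later selection theorems use the smaller classes of energy-variational or measure-valued solutions [2–6]. Eiter, Lasarzik and Śliwiński [4] make the energy defect smaller than any given $\varepsilon>0$. Measurable semiflows were constructed in [5, 6] for compressible flow, with the energy as an extra state variable. None of these selections is known to give weak solutions.

For weak solutions, the following is known.

- Wiedemann [8] proved existence for all $L^2$ data on $\mathbb T^d$, with an initial jump of the energy.
- Székelyhidi and Wiedemann [9] obtained admissible solutions for a dense set of data. They approximate admissible measure-valued solutions by weak solutions, but perturb the datum.
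- Cheskidov, Zeng and Zhang [10] obtained decreasing energy for special classes of rough stationary data.
- For $d=2$, well-posedness holds for generic $L^2$ data [11].
- The strongest general existence result I know is Theorem 1 of the December 2026 preprint [12]. On $\mathbb T^d$, without force, every $L^2$ datum has a global weak solution with $\|v(t)\|\le\|v_0\|$.

I have seen only the concluding part of the proof in [12]. It also passes from a subsolution to a solution, so the methods may overlap. Nothing from [12] is used here.

### 1.3 Results

**Theorem A.** For every $z\in X$ there is $\tau=\tau(z)\in[0,\infty]$ with the following properties.

1. All relaxed solutions coincide for $t\le\tau$. If $z_n\to z$ in $X$ and $v_n\in\mathcal R(z_n)$, then $v_n$ converges to this common solution in $C([0,T];H)$ for every $T<\tau$.
2. There is an admissible weak solution with $\delta_v(t)=0$ for every $t\ne\tau$. Such solutions, all with exactly the data $z$, are $C_w$-dense in $\mathcal R(z)$.
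3. If $\tau<\infty$, there is a continuous strictly increasing $\sigma_0$ on $[\tau,\infty)$, with $\sigma_0(\tau)=0$, such that every continuous $\delta$ with $0\le\delta\le\sigma_0$ equals $\delta_v$ on $(\tau,\infty)$ for some admissible weak solution $v$.

By part 1, the solutions in part 2 miss the energy equality at $\tau$ only if every admissible solution does.

**Corollary.** For $0<T<\infty$ the following are equivalent:

- (i) $T\le\tau(z)$.
- (ii) Whenever $z_n\to z$, every sequence of admissible weak solutions with data $z_n$ converges in $C([0,T'];H)$ for all $T'<T$.
- (iii) All admissible weak solutions with data $z$ agree on $[0,T]$.
- (iv) All solutions in Theorem A(2) agree on $[0,T]$.
- (v) All relaxed solutions with data $z$ agree on $[0,T]$.

Indeed, (i)⇒(ii) is part 1, and (ii)⇒(iii) follows by alternating between two solutions. The implication (iii)⇒(iv) is trivial, (iv)⇒(v) is part 2, and (v)⇒(i) is part 3.

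**Theorem B.**

1. Every $z\in X$ has a global strongly admissible weak solution.
2. For $f=0$ there is a universally measurable map $(t,x)\mapsto S_tx$ from $[0,\infty)\times H$ to $H$ such that
$$S_0=\mathrm{id},\qquad S_{t+s}=S_t\circ S_s\quad\text{for all }s,t\ge0,$$
and every trajectory $t\mapsto S_tx$ is a strongly admissible weak solution. The map $S_t$ is strongly continuous at $x$ whenever $t<\tau(x,0)$.

Let $\mathfrak m(z)$ be the maximal dissipative solution of [1] on $(0,T)$. Its definition is recalled in Section 6.

**Theorem C.**

1. For Euler and Navier–Stokes in any dimension, $\mathfrak m$ is continuous into $L^2(0,T;H)$, with its norm topology, at every point of a dense $G_\delta$ set of data.
2. For every $d\ge2$ there is a bounded Lipschitz domain on which $\mathfrak m$ is not even weakly continuous for the unforced Euler equations. Thus the continuity assertion of [1, Theorem 4.2] is false.
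3. On $\mathbb T^d$, $d\ge3$, no solution map for Euler that agrees with smooth solutions is weakly continuous on all of $X$.

Compared with Theorem 1 of [12], the new points are the energy equality, the energy inequality between all pairs of times, boundaries and forces, the density theorem and its corollary, and the semiflow. I do not claim a local energy inequality, and the semiflow is not canonical.

## 2. Relaxed solutions

For $\varphi\in K$, the quadratic form $q_\varphi(u)=\langle u\otimes u,I-D\varphi\rangle$ is nonnegative and continuous on $H$. Hence it is convex and weakly lower semicontinuous. We say that $v$ has **slack** $\sigma\ge0$ if
$$(v(t)-v(s),\varphi)+\int_s^t\big[q_\varphi(v)-(f,\varphi)\big]\le\int_s^t(e_v-\sigma)\qquad(s<t,\ \varphi\in K).\tag{2}$$
For $\sigma=0$ this is (1). Since $e_v$ is affine in $v$, condition (2) is jointly convex in $(v,\sigma)$.

Let $\mathcal N=\{\varphi\in V:D\varphi=0\}$. This is a finite-dimensional space of rigid motions. Fix an orthonormal basis $(h_l)_{l\ge1}\subset V$ of $H$ that begins with a basis of $\mathcal N$. On uniformly bounded sets of paths, the topology of $C_w$ is given by the norm
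$$|u|_w=\sum_l2^{-l}\sup_{t\le l}|(u(t),h_l)|.$$
Put $M=\|v_0\|+2\|f\|_{L^1(0,\infty;H)}$. For a path $v$, write $z_v(s)=(v(s),f(s+\cdot))$.

**Lemma 1.**

- (a) Every $v\in\mathcal R(z)$ satisfies $\|v(t)\|^2\le e_v(t)\le M^2$ for all $t$.
- (b) If $z_n\to z$ and $v_n\in\mathcal R(z_n)$, a subsequence converges in $C_w$ to an element of $\mathcal R(z)$.
- (c) $\mathcal R(z)$ is nonempty and convex.
- (d) Let $v$ satisfy (1) on $[0,t_0]$ and let $u\in\mathcal R(z_v(t_0))$. Their concatenation has loss $\delta_v(t_0)+\delta_u(t-t_0)$ for $t\ge t_0$. It belongs to $\mathcal R(z)$ and has slack $\delta_v(t_0)\mathbf 1_{(t_0,\infty)}$.

*Proof.* (a) Taking $\varphi=0$ gives $\delta_v\ge0$ almost everywhere. As $\delta_v$ is upper semicontinuous, this holds everywhere. The number $a=\sup_{[0,t]}\|v\|$ then satisfies $a^2\le\|v_0\|^2+2a\|f\|_{L^1}$, which gives both bounds.

(b) For $\varphi\in\mathcal V$, testing with $\pm\varepsilon\varphi$ gives
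$$|(v_n(t)-v_n(s),\varphi)|\le C_\varphi\Big(t-s+\int_s^t\|f_n\|\Big).$$
By Arzelà–Ascoli, a subsequence converges in $C_w$ to some $v$. Then $e_{v_n}\to e_v$ uniformly, and (2) passes to the limit by Fatou's lemma.

(c) Convexity follows from (2). For existence, fix a countable set $\Phi_0=-\Phi_0\subset K$ that contains $0$ and has dense span in $H$. For countable $\Phi$ with $\Phi_0\subset\Phi\subset K$, let $\mathcal R_\Phi$ be the set of paths starting at $v_0$ that satisfy (1) for $\varphi\in\Phi$. It is compact by the arguments for (a) and (b).

By Korn's inequality, each $u\in\mathcal V$ lies in $W^{1,p}$ for all $p<\infty$. Hence $\langle u\otimes u,Du\rangle=\frac12(u,\nabla|u|^2)=0$. The Galerkin solutions in the span of the first $n$ elements of $\Phi$ therefore satisfy the energy equality and are global. As in (b), they have a limit point in $\mathcal R_\Phi$.

So the compact sets $\mathcal R_\Phi$ have the finite intersection property. Their intersection is $\mathcal R(z)$.

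(d) The formula for the loss follows from the definition, and both sides of (1) are additive over time intervals. ∎

Define
$$\tau(z)=\inf\{t:\ \delta_v(t)>0\text{ for some }v\in\mathcal R(z)\},\qquad\inf\emptyset=\infty.$$

**Proof of Theorem A(1).** For $u,v\in\mathcal R(z)$ we have
$$\delta_{(u+v)/2}=\tfrac12(\delta_u+\delta_v)+\tfrac14\|u-v\|^2.$$
Thus $u=v$ before $\tau$, and also at $\tau$ by weak continuity.

Since $\delta_v=0$ on $[0,\tau)$, testing (1) with $\pm\varepsilon\varphi$ shows that $v$ is a weak solution up to time $\tau$. Its norm is continuous on $[0,\tau)$, so it is strongly continuous there.

Let $z_n\to z$, $v_n\in\mathcal R(z_n)$ and $T<\tau$. By Lemma 1(b), $v_n\to v$ weakly, uniformly on $[0,T]$. Since $v([0,T])$ is compact in $H$,
$$\|v_n-v\|^2\le e_{v_n}-2(v_n,v)+\|v\|^2\longrightarrow\delta_v=0$$
uniformly on $[0,T]$. ∎

If $\tau=\infty$, this proves all of Theorem A. **Until the end of Section 4, assume $\tau<\infty$.**

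Restarting a solution to discard its energy defect is a device used in [2, 4, 6]. We average infinitely many restarts.

**Lemma 2.** Some $v^*\in\mathcal R(z)$ has a continuous slack $\sigma$ that vanishes on $[0,\tau]$ and is strictly increasing on $[\tau,\infty)$.

*Proof.* Choose $t_n\ge\tau$ with $t_n\to\tau$, and $v_n\in\mathcal R(z)$ with $c_n:=\delta_{v_n}(t_n)\in(0,M^2]$. By Lemma 1(c,d), we may assume that $v_n$ has slack $c_n\mathbf 1_{(t_n,\infty)}$. By Jensen's inequality, $v^*=\sum_{n\ge1}2^{-n}v_n$ has slack $\sum2^{-n}c_n\mathbf 1_{(t_n,\infty)}$. It therefore also has the smaller slack
$$\sigma(t)=\sum_n2^{-n}c_n\big(1-e^{-(t-t_n)_+}\big).\qquad∎$$

## 3. Strict subsolutions

Korn's inequality and Rellich's theorem give $\|\varphi\|_{H^1}\le C\|D\varphi\|_{L^2}$ on $V\cap\mathcal N^\perp$. Thus $DV$ is closed in $L^2$, and the map $D\varphi\mapsto\varphi$, for $\varphi\in V\cap\mathcal N^\perp$, is compact from $DV$ to $L^2$. Its adjoint $\mathcal T:L^2\to DV$ is compact, and
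$$\langle\mathcal Tg,D\varphi\rangle=(g,\varphi)\qquad\text{for all }\varphi\in V,\text{ provided }g\perp\mathcal N.$$

For symmetric matrix fields in $L^1$, write $A\sim B$ if $\langle A-B,D\varphi\rangle=0$ for all $\varphi\in\mathcal V$. In particular, $aI\sim0$ for every scalar $a\in L^1$. Define
$$p(A)=\sup_{\varphi\in K}\langle A,D\varphi\rangle.$$
A traceless symmetric matrix bounded above by $I$ has norm at most $d$. Hence $p$ is sublinear, respects $\sim$, and satisfies
$$0\le p(A)\le d\|A\|_{L^1},\qquad p(R)\le\int\operatorname{tr}R\quad\text{if }R\ge0.\tag{3}$$

The next lemma is a variant of the Hahn–Banach representation of the Reynolds defect in [3]. Our larger test space yields an integrable stress instead of a measure, which is what lets us handle the boundary.

**Lemma 3.** If $a>p(A)$, there is $R\in L^1$ with $R\ge0$, $R\sim A$ and $\int\operatorname{tr}R=a$.

*Proof.* Consider the convex subset of $L^1$
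$$\mathcal C=\{B:B\sim0\}+\Big\{R\ge0:\int\operatorname{tr}R\le p(A)\Big\}.$$
Suppose $A\notin\overline{\mathcal C}$. Then some symmetric $G\in L^\infty$ satisfies $\langle A,G\rangle>\sup_{B\in\mathcal C}\langle B,G\rangle$.

This $G$ annihilates every $B\sim0$, and in particular the $L^2$-orthogonal complement of $DV$. So $G=D\varphi$ with $\varphi\in\mathcal V$. As $G$ is nonzero and traceless, the essential supremum $s$ of its largest eigenvalue is positive. The supremum over $\mathcal C$ equals $s\,p(A)$. But $\varphi/s\in K$, so $\langle A,G\rangle\le s\,p(A)$, a contradiction.

Hence $A\sim R_1+B$ with $R_1\ge0$, $\int\operatorname{tr}R_1\le p(A)$, and $\|B\|_{L^1}$ as small as we wish. Take $R=R_1+B+(|B|+b)I$ with a suitable constant $b\ge0$. ∎

For $u,g\in H$ with $g\perp\mathcal N$, put
$$\Lambda(u,g)=\sup_{\varphi\in K}\big[(g,\varphi)+q_\varphi(u)\big]=\|u\|^2+p(\mathcal Tg-u\otimes u).$$
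This function is jointly convex and continuous. It is Lipschitz in $u$ on bounded sets, uniformly in $g$.

Let $F(t)=\int_0^tf$, and fix a continuous $\delta:[\tau,\infty)\to[0,\infty)$.

**Definition.** A bounded $v\in C_w$ is a **strict subsolution** for $\delta$ if:

- it equals the common relaxed solution on $[0,\tau]$;
- $v-F\in C^1((\tau,\infty);H)$, and $g_v:=(v-F)'$ is orthogonal to $\mathcal N$;
- the **margin** $\mu_v:=e_v-\delta-\Lambda(v,g_v)$ satisfies $\inf_{t\ge s}\mu_v(t)>0$ for every $s>\tau$.

Define its stress and its **gap** by
$$A_v=\mathcal Tg_v-v\otimes v,\qquad\gamma_v=e_v-\delta-\|v\|^2=\mu_v+p(A_v).$$
For $\tau<s<t$ and $\varphi\in K$,
$$\mathcal E_v(s,t;\varphi)=\int_s^t\langle A_v,D\varphi\rangle\le\int_s^t\gamma_v.\tag{4}$$
The inequality extends to $s=\tau$ by continuity. Hence $v\in\mathcal R(z)$, and $0<\mu_v\le\gamma_v\le M^2$.

**Lemma 4.** Let $u\in\mathcal R(z)$ have a continuous nondecreasing slack $\sigma$ that is positive on $(\tau,\infty)$. Let $0\le\delta\le\sigma/2$ and $\varepsilon>0$. Then there is a strict subsolution $v$ for $\delta$ with $|v-u|_w\le\varepsilon$ and $v-F\in C((\tau,\infty);V)$.

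*Proof.* Take a locally finite smooth partition of unity $(\theta_j)_{j\ge1}$ on $(\tau,\infty)$ with compact supports. Let $a_j=\min\operatorname{supp}\theta_j$. Near $\operatorname{supp}\theta_j$ set
$$u_j=F+P_j\big[(u-F)*\rho_j\big],\qquad g_j=(u_j-F)'.$$
Here $\rho_j\ge0$ is a mollifier in time, and $P_j$ is the orthogonal projection onto the span of $h_1,\dots,h_{l_j}$, with $l_j\ge\dim\mathcal N$.

If $\varphi\in\mathcal N$, all its real multiples lie in $K$, so $(u-F,\varphi)$ is constant. Thus $g_j$ and $u_j-u$ are orthogonal to $\mathcal N$.

Mollifying (2) and applying Jensen's inequality gives
$$\Lambda\big(u*\rho_j,((u-F)*\rho_j)'\big)\le(e_u-\sigma)*\rho_j.$$
The functions $F$, $e_u$, $\sigma$ and $\mathcal Tu$ are norm continuous, and $u$ is weakly continuous. So, choosing first $\rho_j$ narrow and then $l_j$ large, we can make each of
$$\sup_{\operatorname{supp}\theta_j}\big(\Lambda(u_j,g_j)-e_u+\sigma\big)_+,\qquad d\sup_t|\theta_j'|\,\|\mathcal T(u_j-u)\|_{L^1},\qquad2\int\theta_j|(f,u_j-u)|$$
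at most $2^{-j}\sigma(a_j)/12$. We can also arrange $|\theta_j(u_j-u)|_w\le2^{-j}\varepsilon$.

Set $v=u+\sum_j\theta_j(u_j-u)$. This path is bounded, belongs to $C_w$, and satisfies $|v-u|_w\le\varepsilon$. For $t>\tau$,
$$v=\sum\theta_ju_j,\qquad g_v=\sum\theta_jg_j+\sum\theta_j'(u_j-u).$$
Only indices with $a_j\le t$ affect $\Lambda(v,g_v)$ or $e_v$ at time $t$, and for these $\sigma(a_j)\le\sigma(t)$. Convexity of $\Lambda$, (3) and the three bounds now give $\mu_v\ge\sigma-\delta-\sigma/4\ge\sigma/4$. ∎

## 4. Convex integration

We use localized plane waves, following De Lellis and Székelyhidi [7]. Errors are measured in $L^1$ and absorbed by the margin. On the torus we work inside the open unit cube. Put $c=1/(40d)$.

**Proposition 5.** Let $v$ be a strict subsolution and let $\ell,\varepsilon>0$. There are points $t_j$, $j\in\mathbb Z$, increasing from $\tau$ to $\infty$, with $I_j=(t_{j-1},t_{j+1})$ of length at most $\ell$, and divergence-free fields $w_j^\lambda\in C_c^\infty(I_j\times\Omega)$, $\lambda\ge1$, whose supports are disjoint for different $j$, with the following property.

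Whenever each $\lambda_j$ exceeds a threshold depending on $j$, the sum $w=\sum_jw_j^{\lambda_j}$ satisfies $|w|_w\le\varepsilon$, the path $v+w$ is a strict subsolution, and
$$c\gamma_v\le\|w\|^2\le2\gamma_v,\qquad\gamma_{v+w}\le(1-c)\gamma_v\qquad\text{for every }t>\tau.\tag{5}$$

*Proof.* Write $\mu,\gamma,A$ for $\mu_v,\gamma_v,A_v$. Let $\kappa\in(0,\frac12)$ be a small constant depending only on $d$. The symbol $O(\kappa\mu)$ denotes a number, or a field measured in $L^1$, bounded by $C(d)\kappa\mu(t)$.

*Step 1: freezing time.* Let $\mu_j,\gamma_j,A_j$ be the values at $t_j$. By continuity and the positivity of $\mu$, we can choose the points so close together that on $\overline{I_j}$
$$|\mu-\mu_j|+|\gamma-\gamma_j|+\|A-A_j\|_{L^1}+M\|v-v(t_j)\|\le\kappa\mu_j.\tag{6}$$
Choose $\chi_j\in C_c^\infty(I_j)$ with $\sum\chi_j^2=1$. Since $p(A_j)=\gamma_j-\mu_j$, Lemma 3 gives $R_j\ge0$ with
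$$R_j\sim A_j,\qquad\int\operatorname{tr}R_j=\gamma_j-\mu_j/2\ge\gamma_j/2.$$

*Step 2: separating neighbours in space.* There are open sets $U_j\subset\Omega$ with
$$U_j\cap U_{j+1}=\emptyset,\qquad\int_{U_j}\operatorname{tr}R_j=\tfrac14\int\operatorname{tr}R_j.$$
Indeed, for each even $j$ the ham sandwich theorem gives a hyperplane bisecting both measures $\operatorname{tr}R_j\,dx$ and $\operatorname{tr}R_{j+1}\,dx$. Assign one open side to $j$ and the other to $j+1$. Then do the same for each odd $j$, with the two measures restricted to the sides already assigned. Let $U_j$ be the intersection of $\Omega$ with the two sides assigned to $j$.

*Step 3: amplitudes.* Fix $j$. Let $Q_i$ be the finitely many open dyadic cubes of a fine generation that lie in $U_j$. Let $R^i$ and $b_i$ be the averages of $R_j$ and $v(t_j)$ on $Q_i$. If the generation is fine enough, then $\sum_i\int_{Q_i}\operatorname{tr}R_j\ge\gamma_j/10$ and
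$$\sum_i\|R_j-R^i\|_{L^1(Q_i)}+M\Big(\sum_i\|v(t_j)-b_i\|_{L^2(Q_i)}^2\Big)^{1/2}\le\kappa\mu_j.\tag{7}$$

Let $r_i$ be the largest eigenvalue of $R^i$, with unit eigenvector $\xi_i$. Choose $a_i\in C_c^\infty(Q_i)$ with $a_i^2\le r_i$ and $\int a_i^2\ge r_i|Q_i|/2$. Put
$$B_j=\sum_ia_i^2\,\xi_i\otimes\xi_i,\qquad m_j=\int\operatorname{tr}B_j.$$
Replacing $R_j$ by $R^i$ on each $Q_i$ preserves its total trace and produces a field that dominates $B_j$. Therefore, by (3) and (7),
$$2c\gamma_j\le m_j\le\gamma_j,\qquad p(R_j-B_j)\le\gamma_j-\mu_j/2-m_j+d\kappa\mu_j.\tag{8}$$

*Step 4: waves.* On one cube, drop the index $i$ from $a,b,\xi$. Choose a unit vector $\eta\perp\xi$ and set
$$\psi=\lambda\,\eta\cdot(x-tb),\qquad W=-\sqrt2\,\lambda^{-2}\chi_j(t)\,(\xi\,\partial_\eta-\eta\,\partial_\xi)\,\partial_\eta(a\cos\psi).$$
This field is divergence free and compactly supported in the cube. It is orthogonal to all affine fields, and hence to $\mathcal N$. Moreover,
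$$W=\chi_j\operatorname{Re}\big(\alpha_\lambda(x)e^{\mathrm i\psi}\big),\qquad\alpha_\lambda=\sqrt2\,a\xi+O(1/\lambda)\ \text{ in }C^1.\tag{9}$$
Thus $W\otimes W=\chi_j^2a^2(1+\cos2\psi)\,\xi\otimes\xi+O(1/\lambda)$.

Since $\partial_\xi\psi=0$, integration by parts gives, for $\varphi\in V$,
$$(\partial_tW,\varphi)-\big\langle b\otimes W+W\otimes b+\chi_j^2a^2\cos2\psi\ \xi\otimes\xi,\ D\varphi\big\rangle=(h,\varphi),$$
where
$$h=(\partial_t+b\cdot\nabla)W+\chi_j^2\,\partial_\xi(a^2)\cos2\psi\ \xi.$$
In particular, $h\perp\mathcal N$. Since $(\partial_t+b\cdot\nabla)\psi=0$, the field $h$ stays bounded and tends weakly to zero as $\lambda\to\infty$, uniformly in $t$. As $\mathcal T$ is compact, $\mathcal Th\to0$ in $L^1$, uniformly in $t$. Hence
$$\mathcal T\partial_tW-b\otimes W-W\otimes b-W\otimes W\sim-\chi_j^2a^2\,\xi\otimes\xi+o(1).\tag{10}$$

Let $w_j^\lambda$ be the sum of these waves over the cubes. Uniformly in $t$, we have $\|w_j^\lambda\|^2\to\chi_j^2m_j$ and $(v,w_j^\lambda)\to0$. The second limit uses the compactness of $v(\overline{I_j})$. Also $|w_j^\lambda|_w\to0$ and $\int|(f,w_j^\lambda)|\to0$.

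*Step 5: estimates.* Choose the threshold for $\lambda_j$ so that the total error in (10) and the errors in the two uniform limits are at most $\kappa\mu_j$. Require also
$$|w_j^{\lambda_j}|_w\le2^{-|j|}\varepsilon/3,\qquad\int|(f,w_j^{\lambda_j})|\le2^{-|j|}\kappa\inf_{t\ge t_{j-1}}\mu(t).$$
Put $m=\sum\chi_j^2m_j$. At most two indices are active at any time, and their supports are disjoint. Hence
$$\|w\|^2=m+O(\kappa\mu),$$
$$\gamma_{v+w}=\gamma-\|w\|^2-2(v,w)+2\int_0^t(f,w)=\gamma-m+O(\kappa\mu).$$
In particular $w$ is bounded. It belongs to $C_w$, and $|w|_w\le\varepsilon$.

By (6), (7) and Cauchy–Schwarz, replacing the constants $b_i$ by $v$ in (10) costs $O(\kappa\mu)$. Therefore
$$A_{v+w}\sim\sum_j\chi_j^2(R_j-B_j)+O(\kappa\mu).$$
By (8), $p(A_{v+w})\le\gamma-\mu/2-m+O(\kappa\mu)$. Thus, for small $\kappa$,
$$\mu_{v+w}=\gamma_{v+w}-p(A_{v+w})\ge\mu/2-C(d)\kappa\mu\ge\mu/4.$$
So $v+w$ is a strict subsolution.

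Finally, (6) and (8) give $2c\gamma-C(d)\kappa\mu\le m\le\gamma+C(d)\kappa\mu$. Since $\mu\le\gamma$, this yields (5) for small $\kappa$. ∎

**Proof of Theorem A(2,3).** Let $v^0$ be a strict subsolution for $\delta$. For $k\ge1$, apply Proposition 5 to $v^{k-1}$, with length $1/k$ and tolerance $2^{-k}\varepsilon$, to obtain $v^k$. Then
$$\gamma_{v^k}\le(1-c)^kM^2,\qquad\|v^{k+1}-v^k\|^2\le2(1-c)^kM^2.$$
So $v^k$ converges in $H$, uniformly on $[0,\infty)$, to some $v\in C_w$. This limit satisfies $|v-v^0|_w\le\varepsilon$, and $\delta_v=\delta$ at every $t>\tau$.

By (4), $\mathcal E_v(s,t;\varphi)\le0$ for $\tau\le s<t$ and $\varphi\in K$. Testing with small multiples of $\pm\varphi$ gives equality for all $\varphi\in\mathcal V$. Together with the common solution on $[0,\tau]$, this shows that $v$ is an admissible weak solution.

For part 3, obtain $v^0$ by applying Lemma 4 to the path $v^*$ of Lemma 2, and take $\sigma_0=\sigma/2$.

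For part 2, let $u\in\mathcal R(z)$. The path $(1-\theta)u+\theta v^*$ has slack $\theta\sigma$ and tends to $u$ as $\theta\downarrow0$. Apply Lemma 4 and the iteration to it with $\delta=0$. ∎

## 5. Strong admissibility and the semiflow

Call $z$ **wild** if $\tau(z)=0$.

**Lemma 6.** For every $z$ there are $\tau^*\in[0,\infty]$ and a strongly admissible weak solution $u$, defined for finite $t\le\tau^*$, such that:

- $z_u(s)$ is not wild for $s<\tau^*$;
- $z_u(\tau^*)$ is wild if $\tau^*<\infty$;
- every global strongly admissible weak solution with data $z$ agrees with $u$ for $t\le\tau^*$.

*Proof.* Call a strongly admissible solution $u$ on $[0,T]$ *tame* if $z_u(s)$ is not wild for any $s<T$. We allow $T=0$.

A tame solution agrees with every strongly admissible solution with data $z$ on their common interval. Otherwise, let $s$ be the last time up to which they agree. Both shifted solutions are admissible with data $z_u(s)$, and they extend to relaxed solutions by Lemma 1(d). Since $\tau(z_u(s))>0$, they agree beyond $s$, a contradiction.

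Let $\tau^*$ be the supremum of the lengths of tame solutions, and let $u$ be their union. Suppose $\tau^*<\infty$. The equation and the energy bound give a weakly continuous extension to $\tau^*$. The loss remains nondecreasing, by weak lower semicontinuity of the norm.

Suppose that $\tau_1:=\tau(z_u(\tau^*))>0$. Append the common solution of Theorem A(1) for a positive time less than $\tau_1$. None of its states is wild, since restarting at a wild state would produce a relaxed solution with positive loss before $\tau_1$. We obtain a longer tame solution, a contradiction. ∎

**Proof of Theorem B(1).** If $\tau^*=\infty$, take $u$. Otherwise $z_u(\tau^*)$ is wild, and Theorem A(2) gives a solution with these data and zero loss at all times. Append it to $u$. ∎

From now on $f=0$, and $Y\subset H$ is the set of wild data. The usual way to select a semiflow [5] needs compact solution sets, which we lack. Instead we make the trajectories issuing from $Y$ pairwise disjoint and injective for $t>0$. To do this, we record the initial datum and the current time in the frequencies of the waves.

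### Marked solutions

Let $L_n=256^n$. For $x\in H$, extend $x$ by zero outside $\Omega$, or outside the unit cube in the periodic case. Let $\Pi_nx\in L^2(\mathbb R^d)$ be the Fourier projection of this extension to $\{L_n/2\le|\zeta|\le2L_n\}$. Extension by zero maps $H^1$ of a bounded Lipschitz domain boundedly into $H^{1/4}(\mathbb R^d)$. Hence
$$\|\Pi_nx\|\le C4^{-n}\|x\|_{H^1}.\tag{11}$$
Define the *signature* of $x$ by
$$\Sigma(x)=\{n:\|\Pi_nx\|>2^{-n}\}.$$

Partition $\mathbb N$ into infinite sets $N_{kj}$, for $k\ge1$ and $j\in\mathbb Z$. Fix points $\omega_n\in H\times[0,\infty)$ such that each family $\{\omega_n:n\in N_{kj}\}$ is dense. Define
$$\Delta(x)=\lim_{n\in\Sigma(x),\ n\to\infty}\omega_n$$
whenever $\Sigma(x)$ is infinite and the limit exists. This is a Borel map on a Borel subset of $H$.

Call $v\in C([0,\infty);H)$ **marked** if, for every integer $m\ge1$:

- **(M1)** for every $N$ and every $t\in[1/m,m]$, the set $\Sigma(v(t))$ contains some $n\ge N$;
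- **(M2)** there is $N$ such that $\operatorname{dist}(\omega_n,(v(0),t))\le1/m$ whenever $t\in[1/m,m]$, $n\in\Sigma(v(t))$ and $n\ge N$.

A marked path satisfies
$$\Delta(v(t))=(v(0),t)\qquad\text{for every }t>0.\tag{12}$$

**Lemma 7.** Every $y\in Y$ is the initial value of a marked weak solution with constant energy.

*Proof.* Run the iteration of Section 4 with $\tau=0$ and $\delta=0$, starting from $v^0\in C((0,\infty);V)$ given by Lemma 4. Write $t_{kj}$, $I_{kj}$ and $w_{kj}$ for the points, intervals and waves at step $k$. The limit is
$$v=v^0+\sum_{k,j}w_{kj}.$$
It has constant norm, so it is strongly continuous.

We give $w_{kj}$ a frequency $\lambda=L_n$. By (9), its Fourier transform is a finite sum of translates, by vectors of length $L_n$, of Fourier transforms of functions bounded in $H^1(\mathbb R^d)$. Hence, uniformly in $t$,
$$\|w_{kj}-\Pi_nw_{kj}\|\le\frac{C_{kj}}{L_n},\qquad\|\Pi_lw_{kj}\|\le\frac{C_{kj}}{\max(L_l,L_n)}\quad(l\ne n).$$
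The gap $\gamma_{v^{k-1}}$ has a positive minimum on $\overline{I_{kj}}$. We can therefore choose $n=n(k,j)\in N_{kj}$, with $L_n$ beyond the threshold of Proposition 5, so that:

- (a) $\operatorname{dist}(\omega_n,(y,t_{kj}))\le1/k$;
- (b) $\|\Pi_lw_{kj}(t)\|\le2^{-k-|j|}4^{-l}$ for all $t$ and all $l\ne n$;
- (c) $\|\Pi_nw_{kj}(t)\|\ge2^{1-n}$ whenever $t\in I_{kj}$ and $\|w_{kj}(t)\|^2\ge\frac c2\gamma_{v^{k-1}}(t)$.

The numbers $n(k,j)$ are pairwise distinct. By (11) and (b), for $t\in[1/m,m]$,
$$\|\Pi_nv(t)-\Pi_nw_{kj}(t)\|\le C_m4^{-n}\qquad\text{if }n=n(k,j),$$
and $\|\Pi_nv(t)\|\le C_m4^{-n}$ if $n$ is not of this form.

By (5), for every $k$ one of the at most two waves active at time $t$ satisfies the hypothesis of (c). This proves (M1).

Conversely, every $n\in\Sigma(v(t))$ that is large in terms of $m$ equals $n(k,j)$ for some pair with $t\in I_{kj}$. Then $\operatorname{dist}(\omega_n,(y,t))\le2/k$ by (a). Only finitely many intervals $I_{kj}$ with $k<2m$ meet $[1/m,m]$. This proves (M2). ∎

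### Proof of Theorem B(2)

We use the Jankov–von Neumann theorem [13, Theorem 18.1]: a Borel subset of a product of standard Borel spaces admits a universally measurable selection over its projection. Recall also that analytic sets are universally measurable, and that universally measurable maps are closed under composition.

*Selection on $Y$.* The set $Y$ is Borel. Indeed, by Theorem A, $\tau(y,0)<a$ holds exactly when, for some rational $t<a$ and integers $k,l\ge1$, there are $u,v\in\mathcal R(y,0)$ with $|(u(t)-v(t),h_l)|\ge1/k$. For fixed $t,k,l$ this condition on $y$ is closed, by Lemma 1(b).

In the Polish space $C([0,\infty);H)$, the weak solutions with constant energy form a closed set. For fixed $m$ and $N$, the condition in (M1) is open and the condition in (M2) is closed. So the marked solutions form a Borel set.

By Lemma 7, we can select a marked solution $W_y$ with constant energy and $W_y(0)=y$, universally measurably in $y\in Y$. By (12), the map $(y,t)\mapsto W_y(t)$ is injective on $Y\times(0,\infty)$. Its image is
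$$G=\{x:\ \Delta(x)=(y,t)\in Y\times(0,\infty)\text{ and }W_y(t)=x\},$$
which is universally measurable.

*Definition of $S$.* For $x\in Y$, put $\widetilde W_x=W_y(t+\cdot)$ if $x=W_y(t)\in G$, and put $\widetilde W_x=W_x$ if $x\notin G$. For $x\in H$, let $u_x$ and $\tau^*=\tau^*(x)$ be given by Lemma 6. Set
$$S_tx=\begin{cases}u_x(t),&t\le\tau^*,\\ \widetilde W_{u_x(\tau^*)}(t-\tau^*),&t>\tau^*.\end{cases}$$
Each trajectory is a strongly admissible weak solution. The continuity assertion follows from Theorem A(1).

*The semigroup law.* We first claim that
$$S_r(W_y(t))=W_y(t+r)\qquad(y\in Y,\ t>0,\ r\ge0).\tag{13}$$
Let $x=W_y(t)$. The path $W_y(t+\cdot)$ is strongly admissible, so it equals $u_x$ up to time $\tau^*(x)$. If this time is finite, the state reached lies in $G\cap Y$. By definition, the trajectory then continues along $W_y$. This proves (13).

Now let $x\in H$ and $s\ge0$. If $s\le\tau^*(x)$, Lemma 6 gives $\tau^*(S_sx)=\tau^*(x)-s$ and $u_{S_sx}=u_x(s+\cdot)$. Hence $S_rS_sx=S_{r+s}x$. If $s>\tau^*(x)$, there are $y\in Y$ and $t>0$ with $S_{s+r}x=W_y(t+r)$ for all $r\ge0$, and (13) applies.

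*Measurability.* It suffices to consider $x$ in a closed ball. The weakly continuous paths in that ball form a Polish space, and the weak and strong Borel sets of $H$ coincide. The strongly admissible solutions form a Borel set of paths, for two reasons:

- The equation need only be checked at rational times and on a countable $H^1$-dense subset of $K$.
- Monotonicity of the norm fails exactly when $\min_{s\le t}\|v(s)\|<\|v(t)\|$ for some rational $t$. Both sides are lower semicontinuous in $v$.

Select a strongly admissible solution $v_x$ with $v_x(0)=x$, universally measurably in $x$. By Lemma 6, $\tau^*(x)$ is the first time at which $v_x$ meets $Y$, and $u_x=v_x$ until then. The set of paths that meet $Y$ before a given time is analytic. Thus $\tau^*$ is universally measurable, and so is $S$. ∎

## 6. Continuous dependence: proof of Theorem C

Fix $T<\infty$ and a viscosity $\nu\ge0$. Forces lie in $L^1(0,T;H)$ if $\nu=0$, and in $L^2(0,T;H^{-1})$ if $\nu>0$. The set $\mathcal D(z)$ of dissipative solutions in [1] consists of those $v$ in the energy space that satisfy
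$$\tfrac12\|v-\tilde v\|^2(t)\,e^{-k(t)}+\int_0^t\Big[\tfrac\nu2\|\nabla(v-\tilde v)\|^2+\big(\partial_t\tilde v+\tilde v\cdot\nabla\tilde v-\nu\Delta\tilde v-f,\ v-\tilde v\big)\Big]e^{-k}\le\tfrac12\|v_0-\tilde v(0)\|^2\tag{14}$$
for almost every $t$ and every regular solenoidal test field $\tilde v$.

Here $k(t)=\int_0^t\mathcal K(\tilde v)$. The weight $\mathcal K$ is of Serrin type if $\nu>0$. For $\nu=0$ it is Lions' weight $2\|(D\tilde v)_-\|_{L^\infty}$; the factor $2$, which Gronwall's inequality requires, is omitted in [1].

The set $\mathcal D(z)$ is nonempty, convex and weakly-$*$ compact [1]. For $\nu=0$ it contains the admissible weak solutions, by the standard relative energy computation (see [7]). By definition, $\mathfrak m(z)$ is the unique minimizer of $\int_0^T\|v\|^2$ on $\mathcal D(z)$. Let $J(z)$ be the minimum.

**Proof of (1).** Let $z_n\to z$. Taking $\tilde v=0$ in (14) bounds $\mathfrak m(z_n)$ in the energy space. After integration against a nonnegative function of $t$, (14) passes to weak-$*$ limits, because it is convex in $v$ and the data converge strongly. Hence every limit point of $\mathfrak m(z_n)$ lies in $\mathcal D(z)$, and $J$ is lower semicontinuous.

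By Baire's theorem, $J$ is continuous at every point of a dense $G_\delta$ set. At such a point $z$, every limit point of $\mathfrak m(z_n)$ is a minimizer, so it equals $\mathfrak m(z)$. The norms in $L^2(0,T;H)$ converge as well, so the convergence is strong. ∎

**Proof of (2).** We adapt the vortex sheet subsolutions of [14, 15]. Use polar coordinates $(r,\vartheta)$ in the first two variables. Take
$$\Omega=\{1<r<3\}\times(0,1)^{d-2},\qquad f=0,\qquad v_0=r^{-2}\operatorname{sgn}(r-2)\,e_\vartheta.$$
The smooth steady solutions $v_0^n=r^{-2}\tanh(n(r-2))\,e_\vartheta$ converge to $v_0$ in $H$. Using them as test fields in (14) gives $\mathfrak m(v_0^n,0)\equiv v_0^n$. It remains to show that $\mathfrak m(v_0,0)$ is not the constant path $v_0$.

Let $b=2/(9d)$. For $0<t\le1$, let $\zeta$ be $(r-2)/(bt)$ truncated to $[-1,1]$. Set
$$v=r^{-2}\zeta\,e_\vartheta,\qquad\beta=\tfrac b2r^{-2}(\zeta^2-1),\qquad B=\beta\,(e_r\otimes e_\vartheta+e_\vartheta\otimes e_r).$$
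Then $\operatorname{div}B=r^{-2}\partial_r(r^2\beta)\,e_\vartheta=-\partial_tv$, and $\operatorname{div}(v\otimes v)$ is a gradient. Both tensors annihilate the normal on $\partial\Omega$. Hence $\mathcal E_v(s,t;\varphi)=\int_s^t\langle B,D\varphi\rangle$.

Since $B+|\beta|I\ge0$ and $r^2\le9$, (3) gives
$$p(B)\le d\int|\beta|\le\int r^{-4}(1-\zeta^2)=\delta_v.$$
So $v$ satisfies (1) on $[0,1]$ and has positive loss for $t>0$. By Lemma 1(d), $\tau(v_0,0)=0$. Theorem A(3) now gives an admissible weak solution with strictly decreasing energy. Therefore $J(v_0,0)<T\|v_0\|^2$, as required. ∎

**Proof of (3).** We use mixing followed by unmixing, an idea from [16, 17]. Consider velocities $u(t,x_1,x_2)+\theta(t,x_1,x_2)e_3$, where $\theta$ is transported by the planar field $u$.

A shear $u=\dot\beta(t)\phi(x_2)e_1$ solves Euler with force $\ddot\beta\,\phi\,e_1$. Starting and ending at rest, it can produce the displacement $\phi(x_2)e_1$ in time $\ell$ with a force of norm at most $C\|\phi\|_{L^2}/\ell$ in $L^1(0,\infty;H)$. The same holds with $x_1$ and $x_2$ exchanged.

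Let $s_n(\xi)=\operatorname{sgn}\sin(2^{n+1}\pi\xi)$. The two successive displacements
$$2^{-n-1}\mathbf 1_{\{s_{n+1}(x_2)<0\}}\,e_1,\qquad2^{-n-2}\mathbf 1_{\{s_n(x_1)<0\}}\,e_2$$
turn $s_n(x_1)$ first into $s_n(x_1)s_{n+1}(x_2)$, and then into $s_{n+1}(x_2)$. Call this stage $n$, exchanging the two coordinates when $n$ is odd. Perform it during $[1-2^{-n/2},1-2^{-(n+1)/2}]$. Its force has norm $O(2^{-n/2})$.

Start from $s_0(x_1)e_3$ and perform stages $0,\dots,N-1$. During $[1-2^{-N/2},1+2^{-N/2}]$, either do nothing or translate by $2^{-N-1}$ so as to reverse the sign of $\theta$. The translation needs a force of norm $O(2^{-N/2})$. Then undo the stages in the time intervals reflected about $t=1$.

As $N\to\infty$, the forces for both choices converge to the same $f\in L^1(0,\infty;H)$. For $t\ge2$, the velocities are $s_0(x_1)e_3$ and $-s_0(x_1)e_3$ respectively.

For each $N$, replace $s_0$ and the finitely many shear profiles by smooth $L^2$-approximations. The data converge in $X$. The final states converge in $H$, because the measure-preserving shear maps converge in measure. A diagonal choice gives two sequences of smooth solutions whose data have the same limit, but which have different limits for $t\ge2$. ∎

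**Remark.** The continuity assertion of [1] also fails for Navier–Stokes in dimension three. The construction of [18] gives two Leray–Hopf solutions on a smooth bounded domain with zero initial velocity and the same force. The force lies in $L^1_tL^2_x\cap L^2_tH^{-1}_x$, and both solutions lie in Serrin's class away from $t=0$. By weak–strong uniqueness [1, Proposition 3.2], their time translates by $\varepsilon$ are maximal dissipative solutions. As $\varepsilon\downarrow0$, the data of these translates have a common limit, while the solutions do not.
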